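\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=1.02in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks
\setlist[enumerate]{itemsep=0.3em,topsep=0.3em}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\D}{\mathbb D}
\newcommand{\Hh}{\mathbb H}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Chat}{\widehat{\mathbb C}}
\newcommand{\Haus}{\mathcal H^1}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The Hayman--Wu exponent is $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
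\maketitle

\begin{abstract}
Let $f$ map a simply connected domain $\Omega\subsetneq\mathbb C$ conformally
onto the unit disk, and let $L$ be a line or a circle. We prove that $f'$
belongs to $L^p(L\cap\Omega)$ for $1\le p<3/2$ and to weak $L^{3/2}$, and that
it need not belong to $L^{3/2}$. At $p=1$ our inequality is the sharp
Hayman--Wu bound $\pi^2$, with length replaced by a strictly larger weighted
length whose weight cannot be increased anywhere.
\end{abstract}

\section{Introduction}

Consider on the unit disk the weight
\[
  W(w):=\frac{2\log(1/|w|)}{1-|w|^2},
  \qquad\text{which satisfies}\qquad
  W(w)>\frac2{1+|w|^2}>1 .
\]
Given a conformal map $\phi$ of $\D$ onto $\Omega\subsetneq\C$, a line or
circle $L$, and $p\ge1$, define
\[
  \mathcal L_p(\phi,L):=\int_{\phi^{-1}(L\cap\Omega)}
  \left|\frac{\phi'(0)}{\phi'(w)}\right|^{p-1}W(w)\,d\Haus(w).
\]
Thus $\mathcal L_1$ dominates both the Euclidean and the spherical length of
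$\phi^{-1}(L\cap\Omega)$. If $|\phi'(0)|=1$ and $f=\phi^{-1}$, then
$\mathcal L_p$ dominates $\int_{L\cap\Omega}|f'|^p\,|dz|$.

\begin{theorem}\label{thm:main}
There are absolute constants $A$ and $C$ such that, for all $\phi$ and $L$ as
above,
\begin{equation}\label{eq:main}
  \mathcal L_p(\phi,L)\le\frac{\pi^2A^{p-1}}{3-2p},
  \qquad 1\le p<\frac32,
\end{equation}
and, for every Borel set $E\subset L\cap\Omega$,
\begin{equation}\label{eq:endpoint}
  \Haus\bigl(\phi^{-1}(E)\bigr)
  \le C\left(\frac{\Haus(E)}{|\phi'(0)|}\right)^{1/3}.
\end{equation}
These estimates are sharp in the following senses.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item For some $\phi$, the inverse $f$ satisfies
$\int_{(0,1)\cap\Omega}|f'|^{3/2}\,dx=\infty$. In particular, neither the range
of $p$ in \eqref{eq:main} nor the exponent $1/3$ in \eqref{eq:endpoint} can be
increased.
\item The supremum of $\mathcal L_p$ is at least a constant multiple of
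$1/(3-2p)$.
\item The bound $\mathcal L_1\le\pi^2$ fails if $W$ is replaced by any other
continuous function $\widetilde W\ge W$ on $\D\setminus\{0\}$.
\end{enumerate}
\end{theorem}

When $\Omega$ contains the disk bounded by $L$ and $\phi(0)$ is its center, we
also find the best constant for every $p$. Put
\[
  c_p:=\frac{\Gamma(\frac32)\,\Gamma(\frac32-p)}{\Gamma(\frac{3-p}2)^2},
  \qquad\text{so that}\qquad 2\pi c_1=\pi^2 .
\]

\begin{theorem}\label{thm:disk}
Let $\D\subset\Omega\subsetneq\C$, and let $f:\Omega\to\D$ be a conformal
bijection with $f(0)=0$. Then
\begin{equation}\label{eq:disk}
  \int_0^{2\pi}|f'(re^{ix})|^p\,dx\le2\pi c_p,
  \qquad 0<r<1,\quad 1\le p<\frac32 .
\end{equation}
The constant is best possible, even as a bound for
$\int_{\T\cap\Omega}|f'|^p\,|dz|$.
\end{theorem}

The boundedness of the length of $\phi^{-1}(L\cap\Omega)$ is the theorem of
Hayman and Wu \cite{HaymanWu}. {\O}yma placed the best constant between
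$\pi^2$ and $4\pi$ \cite{OymaHarmonic,OymaConstant}, Rohde excluded $4\pi$
\cite{Rohde}, and Ivanisvili \cite{Ivanisvili} recently showed that it equals
$\pi^2$ for lines. The case $p=1$ of \eqref{eq:main} strengthens his theorem.
It also removes the geometric hypothesis from Crane's bound $\pi^2$ for
spherical length \cite{Crane}, which extended work of Brown Flinn
\cite{BrownFlinn}. As for larger exponents, Fern\'andez, Heinonen and Martio
\cite{FHM} proved that $|f'|^p$ is integrable on lines for some $p>1$, and
Baernstein \cite{Baernstein} showed that this fails for some $p<2$; see also
\cite{Villamor}. To our knowledge the critical exponent had not been found. We
do not determine the best constant in \eqref{eq:main} for $1<p<3/2$.

The proof starts from a domain containing the upper half-plane and a conformal
map $F$ of that domain onto the half-plane. The new ingredient,
Lemma~\ref{lem:calibration}, is an explicit function $M$ such that
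\[
  c_p^{-1}|F'|^p\le\Re (F')^p-\partial_xM
\]
on horizontal lines. This is a Bellman function argument. Its inputs are
Bieberbach's inequality, the Kraus--Nehari bound for the Schwarzian derivative
\cite{Nehari}, and J{\o}rgensen's convexity theorem \cite{Jorgensen}, which
Brown Flinn introduced into this problem. When $F'$ is periodic, the mean of
the right side is given by the mean value theorem, and
Theorem~\ref{thm:disk} follows. At $p=3/2$ the left side vanishes, but
differentiation in $p$ still produces a weak-type estimate. We reach general
domains by folding the complement across $L$, a form of polarization
\cite{Solynin}. The constant $\pi^2$ comes from a short maximum principle on
the reflected domains used by {\O}yma and Ivanisvili. For the examples we
attach small circular caps to the boundary, in the spirit of
\cite{OymaConstant}.

We write $z=x+iy$, $\Hh=\{y>0\}$ and $\T=\partial\D$. The Green function of
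$\Omega$ is $g_\Omega$, and $\lambda_\Omega$ is its hyperbolic density, with
$\lambda_\D(w)=2/(1-|w|^2)$. If $f:\Omega\to\D$ is conformal and $f(z_0)=0$,
then
\begin{equation}\label{eq:basic}
  |f'|=\tfrac12\bigl(1-e^{-2g_\Omega(\cdot,z_0)}\bigr)\lambda_\Omega,
  \qquad
  \frac1{2\dist(\cdot,\partial\Omega)}\le\lambda_\Omega
  \le\frac2{\dist(\cdot,\partial\Omega)}.
\end{equation}
The classical distortion theorems and the kernel theorem can be found in
\cite{Duren}. The letter $C$ denotes absolute constants.

\section{The calibration identity}

For $\frac12<p<2$ put $a=p-1$, $q=2a$, and
\begin{equation}\label{eq:gamma}
  \gamma_p:=\frac{\int_0^{\pi/2}\cos p\theta\,\cos^{-a}\theta\,d\theta}
                 {\int_0^{\pi/2}\cos^{-a}\theta\,d\theta}
  =\frac{\Gamma(\frac{3-p}2)^2}{\Gamma(\frac32)\,\Gamma(\frac32-p)} .
\end{equation}
The evaluation follows from Cauchy's beta integral
\[
  \int_0^{\pi/2}\cos\mu\theta\,\cos^\nu\theta\,d\theta
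  =\frac{\pi\,\Gamma(\nu+1)}
  {2^{\nu+1}\Gamma(1+\frac{\nu+\mu}2)\,\Gamma(1+\frac{\nu-\mu}2)},
  \qquad\nu>-1 .
\]
Thus $\gamma_p=1/c_p$ for $p<3/2$, while $\gamma_{3/2}=0$ and
$\gamma_*:=-\partial_p\gamma_p|_{p=3/2}>0$. For $|\theta|<\pi/2$ define
\begin{align*}
  \chi(\theta)&=\cos^{a-1}\theta\int_0^\theta(\cos ps-\gamma_p)\cos^{-a}s\,ds,\\
  \zeta(\theta)&=\cos^{a-3}\theta\int_\theta^{\pi/2}\chi(s)\cos^{2-a}s\,ds .
\end{align*}
The function $\chi$ is odd and $\zeta$ is even. By \eqref{eq:gamma}, we may
replace $\int_0^\theta$ by $-\int_\theta^{\pi/2}$ in the first formula. The
substitution $\pi/2-s=r(\pi/2-\theta)$ then shows that $\chi$ and $\zeta$ are
smooth in $(\theta,p)$ up to $\theta=\pm\pi/2$. They satisfy
\begin{equation}\label{eq:ode}
  \chi'\cos\theta=(1-a)\chi\sin\theta+\cos p\theta-\gamma_p,
  \qquad
  \zeta'\cos\theta=(3-a)\zeta\sin\theta-\chi .
\end{equation}
Our Bellman function is
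\[
  B(\theta,b)=q\,(b+\sin\theta)\,\zeta(\theta)-\chi(\theta).
\]

\begin{lemma}\label{lem:signs}
If $1\le p\le3/2$, then $\zeta>0$ and $B_\theta<0$ for $|\theta|\le\pi/2$ and
$|b|\le1$.
\end{lemma}

\begin{proof}
In the variable $X=\sin\theta$ we have
$\cos\theta\,\partial_\theta=(1-X^2)\partial_X$, so the solutions of
\eqref{eq:ode} are analytic for $|X|<1$. Write
\[
  \chi=\sum_{n\ge0}\chi_nX^{2n+1},\qquad
  \zeta=\sum_{n\ge0}\zeta_nX^{2n},\qquad
  \cos p\theta=1-\sum_{n\ge1}e_nX^{2n}.
\]
Here $e_1=p^2/2$ and $e_{n+1}=\frac{4n^2-p^2}{(2n+1)(2n+2)}e_n>0$. With
\begin{align*}
  (\mathcal Ax)_n&=(2n+2-a)x_n-(2n+3)x_{n+1},\\
  (\mathcal Bx)_n&=(2n+3-a)x_n-(2n+2)x_{n+1},
\end{align*}
equations \eqref{eq:ode} give $(\mathcal A\chi)_n=e_{n+1}$ and
$(\mathcal B\zeta)_n=\chi_n$ for $n\ge0$.

\smallskip
\noindent\emph{A comparison principle.}
Suppose that $\sum x_nX^{2n}$ is bounded on $[0,1)$, and that either
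$(\mathcal Ax)_n\ge0$ for all $n\ge m$ or $(\mathcal Bx)_n\ge0$ for all
$n\ge m$. Then $x_m\ge0$. Otherwise induction gives
$(2n+1)x_n\le(2m+1)x_m<0$ for $n\ge m$, and the series is unbounded.

\smallskip
\noindent\emph{The coefficients.}
The principle and the recurrences show first that $\chi_n>0$ and then that
$\zeta_n>0$. Next take
\[
  x_n=e_{n+1}-(1-a)\chi_n=(2n+1)\chi_n-(2n+3)\chi_{n+1}.
\]
Then $(\mathcal Ax)_n=(2n+1)e_{n+1}-(2n+3)e_{n+2}\ge0$, because
$(2n+1)(2n+4)\ge4(n+1)^2$. Hence
\[
  (2n+3)\chi_{n+1}\le(2n+1)\chi_n,\qquad n\ge0 .
\]
For $x_n=\chi_n-2\zeta_n$ this gives
$(\mathcal Bx)_n\ge\bigl(\frac{2n+1}{2n+3}-a\bigr)\chi_n\ge0$ when $n\ge1$.
Therefore $\zeta_n\le\chi_n/2$ for $n\ge1$. In particular
$2\zeta_1\le\chi_0/3$, and
$\zeta_0=(\chi_0+2\zeta_1)/(3-a)\le8\chi_0/15$. Together these bounds yield
\[
  (2n+1)\zeta_n+(2n+2)\zeta_{n+1}<(2n+1)\chi_n,\qquad n\ge0 .
\]
Multiply by $X^{2n}$ and sum. We get
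$\bigl|\partial_X\bigl((b+X)\zeta\bigr)\bigr|<\partial_X\chi$ for $|X|<1$. As
$0\le q\le1$, this proves $B_\theta<0$ for $|\theta|<\pi/2$. Also
$\zeta\ge\zeta_0>0$.

\smallskip
\noindent\emph{The endpoints.}
Differentiating \eqref{eq:ode} at $\theta=\pi/2$ gives
$(2-a)\chi'=p\sin(p\pi/2)>0$ and $(4-a)\zeta'=\chi'$. Hence
$B_\theta\le2\zeta'-\chi'<0$ there. The other endpoint follows from
$B(-\theta,-b)=-B(\theta,b)$.
\end{proof}

\begin{lemma}[Calibration lemma]\label{lem:calibration}
Let $F$ map a domain $D$, with $\Hh\subset D\subsetneq\C$, conformally onto
$\Hh$, and assume that $\Re F'>0$ on $\Hh$. On $\Hh$ write
$F'=\rho e^{i\theta}$ with $|\theta|<\pi/2$, and put
\[
  R=\frac{\Im F}{\rho}=\frac1{\lambda_D},\qquad
  b=-\frac{R_x}2,\qquad \kappa=R_y,\qquad \delta=1-b^2-Rb_x .
\]
Then $|b|\le1$, $\kappa\ge0$ and $\delta\ge0$. Moreover, for $\frac12<p<2$,
\begin{equation}\label{eq:identity}
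  \partial_x\bigl(R\rho^pB(\theta,b)\bigr)=\rho^p\Lambda,
\end{equation}
where
\begin{equation}\label{eq:Lambda}
  \Lambda=\cos p\theta-\gamma_p-q(1-q)(b+\sin\theta)^2\zeta
  -q\delta\zeta+\kappa B_\theta .
\end{equation}
\end{lemma}

\begin{proof}
Fix $z\in\Hh$, and let $\psi:\D\to D$ be conformal with $\psi(0)=z$. Then
$R(\psi(w))=\frac12(1-|w|^2)|\psi'(w)|$. Let $S$ denote the Schwarzian
derivative. Bieberbach's inequality $|\psi''(0)|\le4|\psi'(0)|$ and the
Kraus--Nehari inequality $|S_\psi(0)|\le6$ become
\[
  |\nabla R|\le2,\qquad R^2|S_F|\le\tfrac32 .
\]
In particular $|b|\le1$. J{\o}rgensen's theorem \cite{Jorgensen} states that a
disk or half-plane contained in $D$ is convex for the hyperbolic metric of $D$.
The geodesic curvature of a horizontal line in the metric $|dz|/R$, taken with
respect to the upward normal, is $R_y$. Thus $\kappa\ge0$.

Let $X=\sin\theta$. We have $\nabla\Im F=\rho(\sin\theta,\cos\theta)$ and
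$(\log\rho)_y=-\theta_x$, so differentiation of $R\rho=\Im F$ gives
\begin{equation}\label{eq:kinematics}
  R(\log\rho)_x=X+2b,\qquad R\theta_x=\kappa-\cos\theta .
\end{equation}
Hence $N:=RF''/F'$ equals $X+2b+i(\kappa-\cos\theta)$. It satisfies
$RN_x=-2bN+\frac12N^2+R^2S_F$, and the real part of this equation is
\[
  (\kappa-\cos\theta)\cos\theta+2Rb_x
  =-2b(X+2b)+\tfrac12(X+2b)^2-\tfrac12(\kappa-\cos\theta)^2+R^2\Re S_F .
\]
This simplifies to $4\delta=3+\kappa^2-2R^2\Re S_F$, so $\delta\ge0$.

By \eqref{eq:kinematics}, the left side of \eqref{eq:identity} is $\rho^p$
times
\[
  (pX+qb)B+(\kappa-\cos\theta)B_\theta+q(1-b^2-\delta)\zeta .
\]
By \eqref{eq:ode},
\[
  B_\theta\cos\theta=q(1-X^2)\zeta+q(b+X)\bigl((3-a)X\zeta-\chi\bigr)
  -(1-a)X\chi-\cos p\theta+\gamma_p .
\]
After substitution the terms containing $\chi$ cancel. Apart from
$-q\delta\zeta$, the terms containing $\zeta$ add up to
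\[
  q(b+X)\bigl(pX+qb-(3-a)X+X-b\bigr)\zeta=-q(1-q)(b+X)^2\zeta .
\]
This is \eqref{eq:Lambda}.
\end{proof}

\begin{remark}[The extremal map]\label{rem:extremal}
For $1\le p\le3/2$ the last three terms in \eqref{eq:Lambda} are nonpositive.
All three vanish on $(-1,1)$ for the map
$H_2(z)=\frac12(z+\sqrt{z^2-1})$ of $\C\setminus\{x\in\R:|x|\ge1\}$ onto $\Hh$.
Indeed, on that interval $R=1-x^2$, $\kappa=0$, $b=x=-\sin\theta$, and
$H_2'=e^{i\theta}/(2\cos\theta)$.
\end{remark}

\section{The case of a domain containing the disk}\label{sec:disk}

Let $f$ and $\Omega$ be as in Theorem~\ref{thm:disk}. The map $z\mapsto e^{iz}$
is a universal covering of $\Omega\setminus\{0\}$ by
$D=\{z:e^{iz}\in\Omega\}\supset\Hh$. Hence $f$ lifts to a conformal map $F$ of
$D$ onto $\Hh$, with
\[
  e^{iF(z)}=f(\xi),\qquad F'(z)=\frac{\xi f'(\xi)}{f(\xi)},\qquad \xi=e^{iz}.
\]
Both $\Im F$ and $F'$ have period $2\pi$. By Schwarz's lemma, $\Im F\ge y$ and
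$|f'(\xi)|\le|F'(z)|$ on $\Hh$. By J{\o}rgensen's theorem $f(\D)$ is
hyperbolically convex, hence starlike about $0$, and so $\Re F'>0$ on $\Hh$.

Integrate \eqref{eq:identity} over a period of a horizontal line in $\Hh$. For
$1\le p<3/2$, Lemmas~\ref{lem:signs} and~\ref{lem:calibration} give
\[
  \gamma_p\int_{-\pi}^{\pi}|F'(x+iy)|^p\,dx
  \le\Re\int_{-\pi}^{\pi}F'(x+iy)^p\,dx=2\pi .
\]
The last equality is the mean value property of $(\xi f'/f)^p$. This proves
\eqref{eq:disk}. At the endpoint we have the following substitute.

\begin{lemma}\label{lem:weak}
For every $t>0$,
\[
  \Haus\{x\in[-\pi,\pi]\cap D:|F'(x)|>t\}\le Ct^{-3/2}.
\]
\end{lemma}

\begin{proof}
We work on a horizontal line in $\Hh$. All functions are evaluated at $p=3/2$,
where $q=1$, and a dot denotes $\partial_p$. By \eqref{eq:Lambda},
Lemma~\ref{lem:signs} and compactness, there is an absolute $c>0$ such that
\begin{equation}\label{eq:Lambda-bounds}
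  \Lambda\le\cos\tfrac{3\theta}2-c(\delta+\kappa),\qquad
  \dot\Lambda\ge-\theta\sin\tfrac{3\theta}2+\gamma_*-C(\delta+\kappa).
\end{equation}
In the second inequality we dropped the term $2(b+\sin\theta)^2\zeta\ge0$.
Put $\sigma=R(\log\rho)_x$, so that $|\sigma|\le3$ by \eqref{eq:kinematics}.
Differentiation of \eqref{eq:identity} in $p$ gives
\begin{equation}\label{eq:dot-identity}
  \partial_x(R\rho^{3/2}\dot B)=\rho^{3/2}(\dot\Lambda-\sigma B).
\end{equation}

Let $0<\varepsilon\le1$, $h(s)=(1+e^{\varepsilon s})^{-1}$,
$\ell=\log(\rho/t)$, and $\eta=-h'(\ell)$. Since
$h'(s)=-\varepsilon/(4\cosh^2(\varepsilon s/2))$, we have
\[
  0<\eta\le\varepsilon h(\ell),\qquad
  |h''(\ell+i\tau)|\le C\varepsilon\eta\quad\text{for }|\tau|\le\pi/2 .
\]
Define
\[
  \Phi=\Re\frac{(F')^{3/2}}{1+(F'/t)^\varepsilon},
  \qquad
  M=R\rho^{3/2}\bigl(h(\ell)B-\eta\dot B\bigr).
\]
Taylor's formula for $h(\ell+i\theta)$, together with \eqref{eq:identity} and
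\eqref{eq:dot-identity}, gives
\begin{align*}
  \Phi&=\rho^{3/2}\bigl(h(\ell)\cos\tfrac{3\theta}2
        +\eta\,\theta\sin\tfrac{3\theta}2+O(\varepsilon\eta)\bigr),\\
  M_x&=\rho^{3/2}\bigl(h(\ell)\Lambda-\eta\dot\Lambda+h''(\ell)\sigma\dot B\bigr).
\end{align*}
By \eqref{eq:Lambda-bounds}, for a sufficiently small absolute $\varepsilon$,
\[
  \Phi-M_x\ge\rho^{3/2}\Bigl(\bigl(ch(\ell)-C\eta\bigr)(\delta+\kappa)
  +(\gamma_*-C\varepsilon)\eta\Bigr)\ge\frac{\gamma_*}2\,\eta\rho^{3/2}.
\]
Over a period, $M_x$ has mean zero and $\Phi$ has mean
$(1+t^{-\varepsilon})^{-1}\le1$. On the set where $t<\rho\le2t$, the function
$\eta$ is bounded below by an absolute constant. This set therefore has length
at most $Ct^{-3/2}$ in each period. Sum over $t,2t,4t,\dots$, let
$y\downarrow0$, and apply Fatou's lemma.
\end{proof}

\section{Two reflection estimates}

The first estimate frees Lemma~\ref{lem:weak} from the assumption that the
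complement lies on one side of the line. A star denotes reflection, and
$v^*(z)=v(z^*)$.

\begin{lemma}[Folding lemma]\label{lem:folding}
Let $\Delta=\{|z|\le2\}$, and let $K$ be a continuum with
$\partial\Delta\subset K\subset\Delta$. Let $v$ be continuous and subharmonic
in $\{|z|<2\}$, with $0\le v\le1$ and with $v=0$ on $K\cap\{|z|<2\}$. Then
\[
  \Haus\{x\in(-1,1)\setminus K:v(x)>t\dist(x,K)\}\le Ct^{-3/2},\qquad t>0 .
\]
\end{lemma}

\begin{proof}
The folded set $K^-=\{x-i|y|:x+iy\in K\}$ is a continuum containing the lower
half of $\partial\Delta$. Hence
\[
  \widetilde K=\bigl(K^-\cup\{y\le0,\ |x|\le\pi,\ |z|\ge2\}\bigr)+2\pi\mathbb Z
\]
is closed and connected. Let $\Omega$ be the component containing $\D$ of the
complement of the continuum $\exp(i\widetilde K)\cup\{\infty\}$. It is simply
connected. Take $D$ and $F$ as in Section~\ref{sec:disk}, and note that
$(-1,1)\setminus K\subset D$. The function $u=\Im F$, extended by zero, is
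continuous on $\C$, is harmonic off $\widetilde K$, and satisfies
$u\ge\max\{y,0\}$.

Fix $x_0\in(-1,1)\setminus K$. On $Q=\{|z-x_0|\le1\}$ put
\[
  U=4u+(x-x_0)^2-y^2-2y .
\]
This function is harmonic in the interior of $Q$ away from $K^-$. It is
nonnegative on the lower half of $Q$, and on $\partial Q$ it equals
$1+4u-2y^2-2y\ge1$. With $z^*=\overline z$, set
\[
  m_1=\max_{Q\cap\{y\ge0\}}\bigl(\max\{v,v^*\}-U\bigr),
  \qquad
  m_2=\max_Q\,(v+v^*-U-U^*).
\]
Suppose that $m_1>0$. The first function is subharmonic in the open upper
half-disk and nonpositive on the semicircle. Its maximum is thus attained on
$\R$, and so $m_2\ge2m_1$. The second function is subharmonic off $K\cup K^*$
and nonpositive on $\partial Q$. Its maximum is thus attained on $K\cup K^*$,
and by symmetry at a point with $y\ge0$. There one of $v,v^*$ vanishes and
$U^*\ge0$, so $m_2\le m_1$. This is a contradiction.

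Consequently $v(x_0)\le U(x_0)=4u(x_0)$. Since
$\dist(x_0,\partial D)\le\dist(x_0,K^-)=\dist(x_0,K)$, we obtain from
\eqref{eq:basic}
\[
  v(x_0)\le\frac{4|F'(x_0)|}{\lambda_D(x_0)}\le8\,|F'(x_0)|\dist(x_0,K).
\]
Lemma~\ref{lem:weak} finishes the proof.
\end{proof}

The second estimate is the case $p=1$ of \eqref{eq:main}, because
$W(w)=g_\D(w,0)\lambda_\D(w)$.

\begin{lemma}\label{lem:green}
If $\Omega\subsetneq\C$ is simply connected and $L$ is a line or circle, then
\[
  \int_{L\cap\Omega}g_\Omega(z,\xi)\,\lambda_\Omega(\xi)\,|d\xi|\le\pi^2,
  \qquad z\in\Omega .
\]
\end{lemma}

\begin{proof}
It suffices to bound the integral $P(z)$ over a finite union $J$ of compact
arcs of $L\cap\Omega$. Extended by zero to $K=\Chat\setminus\Omega$, the
function $P$ is continuous on $\Chat$, and it is harmonic in
$\Omega\setminus J$. It attains its maximum $m$ at some $x_0\in J$.

Now let the star denote reflection in $L$, and let $V$ be the component of
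$\Chat\setminus(K\cup K^*)$ containing $x_0$. Then $V^*=V$. If $K\cup K^*$ is
connected, $V$ is conformally the strip $\{|\Im s|<\pi/2\}$, with the
reflection acting as $s\mapsto\overline s$. Otherwise $L\subset V$, and $V$ is
a symmetric ring domain, that is, the quotient of this strip by a real
translation. In both cases $\tau=\Im s$ is a harmonic function on $V$ that
vanishes exactly on $L\cap V$, where
$|\nabla\tau|=\lambda_V\ge\lambda_\Omega$.

The distributional Laplacian of $P+P^*+2\pi|\tau|$ in $V$ is
\[
  4\pi(\lambda_V-\lambda_\Omega\mathbf 1_J)\,\Haus|_{L\cap V}\ge0 .
\]
At every point of $\partial V$ one of $P,P^*$ vanishes, so the boundary upper
limits of this subharmonic function are at most $m+\pi^2$. Its value at $x_0$
is $2m$. Hence $m\le\pi^2$.
\end{proof}

\section{The lower construction}

In this section all domains are simply connected proper subdomains of $\C$
containing $\Hh$. Fix $z_0\in\Hh$, and let $f_\Omega:\Omega\to\D$ be conformal
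with $f_\Omega(z_0)=0$. Call $x\in\R$ \emph{free} for $\Omega$ if $\Omega$
coincides with $\Hh$ near $x$. The map $f_\Omega$ extends conformally across
each free point.

For $1<\alpha\le2$ let
\[
  D_\alpha=\Bigl\{0<\arg\frac{z-1}{z+1}<\alpha\pi\Bigr\},\qquad
  H_\alpha(z)=\frac1\alpha\coth\frac s\alpha,
\]
where $z=\coth s$ and $-\alpha\pi/2<\Im s<0$. Then $H_\alpha$ maps $D_\alpha$
conformally onto $\Hh$, and $H_2$ is the map of Remark~\ref{rem:extremal}. For
$\alpha<2$, the domain $D_\alpha$ is $\Hh$ with a bounded circular cap attached
along $(-1,1)$. We have $H_\alpha'=1+O(|z|^{-2})$ at infinity in
$\overline\Hh$. For real $|x|>1$, with boundary values taken from $\Hh$,
\begin{equation}\label{eq:Hprime}
  1\le H_\alpha'(x)=\Bigl(\frac{\sinh s}{\alpha\sinh(s/\alpha)}\Bigr)^2
  \le H_2'(x).
\end{equation}

\begin{lemma}\label{lem:caps}
Let $1\le p<3/2$, $0<c<c_p$ and $\eta>0$, and let $\psi>0$ be continuous on
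$\R$. Let $J$ be a finite union of bounded open intervals such that all points
of $\overline J$ are free for $\Omega$. Then there is a domain
$\Omega'\supset\Omega$ with $\Omega'\setminus\Omega\subset J\times(-\eta,0]$
and
\[
  \int_{J\cap\Omega'}|f_{\Omega'}'|^p\,\psi\,dx
  \ge c\int_J|f_\Omega'|^p\,\psi\,dx .
\]
\end{lemma}

\begin{proof}
\emph{One cap.}
For $\alpha<2$ and large $m$, let $\lambda_{\alpha,m}(x)$ be the infimum of
$\lambda_D(x)$ over all domains $D$ that coincide with $D_\alpha$ in
$\{|z|<m\}$. Define the gain and the loss of a cap by
\[
  G=\int_{-1}^1(\lambda_{\alpha,m}\Im H_\alpha)^p\,dx,
  \qquad
  \ell=2-\int_{1<|x|<m}\bigl((H_\alpha')^p-1\bigr)\,dx .
\]
Let $m\to\infty$ and then $\alpha\uparrow2$. By the kernel theorem,
$\lambda_{\alpha,m}\Im H_\alpha\to|H_\alpha'|$ on $(-1,1)$ in the first limit.
Fatou's lemma and Remark~\ref{rem:extremal} give
\[
  \liminf G\ge\int_{-1}^1|H_2'|^p\,dx
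  =2^{-p}\int_{-\pi/2}^{\pi/2}\cos^{1-p}\theta\,d\theta .
\]
Cauchy's theorem in $\Hh$ gives $\int_\R((H_2')^p-1)\,dx=0$. Hence, by
\eqref{eq:Hprime} and dominated convergence,
\[
  \lim\ell=\Re\int_{-1}^1(H_2')^p\,dx
  =2^{-p}\int_{-\pi/2}^{\pi/2}\cos p\theta\,\cos^{1-p}\theta\,d\theta .
\]
Take $c<c'<c_p$. By \eqref{eq:gamma} we can fix $\alpha<2$ and $m$ so that the
cap lies in $\{|z|<m/2\}$, $0<\ell\le2$, and $G\ge c'\ell$. Put
$\beta=\ell/(2m)\in(0,1)$.

\smallskip
\noindent\emph{One generation of caps.}
Suppose that $\Omega_1$ is obtained from $\Omega$ by attaching finitely many
caps in $J\times(-\eta,0]$ with disjoint closures. Let $J_1$ be the set of
points of $J$ that remain free, and put
\[
  \mathcal G(\Omega_1)=\int_{J\cap\Omega_1}|f_{\Omega_1}'|^p\psi\,dx,
  \qquad
  \mathcal E(\Omega_1)=\int_{J_1}|f_{\Omega_1}'|^p\psi\,dx .
\]
Both are finite, since the only singularities are corners and $p<2$. We claim
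that there are domains $\Omega_2$ of the same kind satisfying, up to
arbitrarily small additive errors,
\begin{equation}\label{eq:generation}
  \mathcal G(\Omega_2)\ge\mathcal G(\Omega_1)+c'\beta\,\mathcal E(\Omega_1),
  \qquad
  \mathcal E(\Omega_2)\ge(1-\beta)\,\mathcal E(\Omega_1).
\end{equation}

Choose a finite union of compact intervals in $J_1$ carrying nearly all of
$\mathcal E(\Omega_1)$. Tile it, up to length $O(\varepsilon)$, by intervals of
length $2m\varepsilon$ with centers $x_j$, and set
\[
  \Omega_2=\Omega_1\cup\bigcup_j(x_j+\varepsilon D_\alpha).
\]
For small $\varepsilon$ this is a domain of the required kind. Put
$d_j=|f_{\Omega_1}'(x_j)|$. The function
\[
  U_j(z)=\frac{g_{\Omega_2}(x_j+\varepsilon z,z_0)}{\varepsilon d_j}
\]
is positive and superharmonic on $D_\alpha$. Since
$g_{\Omega_2}\ge g_{\Omega_1}$, for each fixed $N$ we have
$U_j\ge(1-o(1))y$ on $\Hh\cap\{|z|=N\}$ as $\varepsilon\to0$, uniformly in $j$.
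On that semicircle $\Im H_\alpha\le(1+O(N^{-2}))y$. Apply the minimum principle
in $D_\alpha\cap\{|z|<N\}$. As $N$ is arbitrarily large, we obtain
\[
  U_j\ge(1-o(1))\Im H_\alpha\qquad\text{on }D_\alpha\cap\{|z|<m\}.
\]
Take normal derivatives for $1<|x|<m$, and use \eqref{eq:basic} for $|x|<1$.
The result is
\[
  |f_{\Omega_2}'(x_j+\varepsilon x)|\ge(1-o(1))\,d_j
  \begin{cases}
    H_\alpha'(x),&1<|x|<m,\\
    \lambda_{\alpha,m}(x)\Im H_\alpha(x),&|x|<1 .
  \end{cases}
\]
Up to factors $1-o(1)$, the $j$th tile therefore contributes at least
$(2m-\ell)\varepsilon d_j^p\psi(x_j)$ to $\mathcal E(\Omega_2)$ and at least
$G\varepsilon d_j^p\psi(x_j)$ to $\mathcal G(\Omega_2)$. The sum
$\sum_j2m\varepsilon d_j^p\psi(x_j)$ is a Riemann sum for nearly all of
$\mathcal E(\Omega_1)$. Finally, by the kernel theorem and Fatou's lemma, the
set $J\cap\Omega_1$ contributes at least $\mathcal G(\Omega_1)-o(1)$ to
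$\mathcal G(\Omega_2)$. This proves \eqref{eq:generation}.

\smallskip
\noindent\emph{Iteration.}
Starting from $\Omega$, we reach after $n$ generations
$\mathcal G\ge c'(1-(1-\beta)^n)\mathcal E(\Omega)$, up to an arbitrarily small
error. For large $n$ this exceeds $c\,\mathcal E(\Omega)$.
\end{proof}

\section{Completion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:disk}]
Inequality \eqref{eq:disk} was proved in Section~\ref{sec:disk}, and it bounds
the integral over $\T\cap\Omega$ by Fatou's lemma. For sharpness let
$T(z)=(z-i)/(z+i)$. Apply Lemma~\ref{lem:caps} to $\Hh$ with $z_0=i$,
$\eta=1/2$ and $\psi=|T'|^{1-p}$. The domain $T(\Omega')$ is bounded and
contains $\D$, and $f=f_{\Omega'}\circ T^{-1}$ satisfies
\[
  \int_{\T\cap T(\Omega')}|f'|^p\,|dz|\ge c\int_J|T'|\,dx .
\]
The right side tends to $2\pi c_p$ as $c\uparrow c_p$ and $J\uparrow\R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
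For the two inequalities we normalize $\phi(0)=0$ and $\phi'(0)=1$, and we put
$f=\phi^{-1}$.

\smallskip
\noindent\emph{The endpoint estimate.}
Let $K=\{1/z:z\in\Chat\setminus\Omega\}$ and $\hat f(z)=f(1/z)$. Let
$g=-\log|\hat f|$, extended by zero to $K$. The continuum $K$ has capacity $1$,
and hence diameter at least $1$. The map $1/\phi(1/\xi)$ belongs to the class
$\Sigma$, so by Loewner's distortion theorem its derivative has modulus at
least $1-|\xi|^{-2}$. Integration gives $\dist(z,K)\ge2\cosh g(z)-2\ge g(z)^2$.
Together with \eqref{eq:basic}, in the form given by the Schwarz--Pick lemma on
a disk disjoint from $K$, this yields
\begin{equation}\label{eq:sigma}
  |\hat f'(z)|\le\frac{2g(z)}{\dist(z,K)},\qquad g(z)\le\dist(z,K)^{1/2}.
\end{equation}

Let $L'$ be the image of $L$ under $1/z$. Let $r$ be the minimum of $1$ and the
radius of $L'$, with $r=1$ for a line. We can cover $L'\cap\{|z|\le8\}$ by at
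most $C$ arcs $T((-1,1))$, where $T$ is a M\"obius map taking $\R$ into $L'$
and $r/C\le|T'|\le r/10$ on $\Delta=\{|z|\le2\}$. If $T(\Delta)$ misses $K$,
then \eqref{eq:sigma} gives $|\hat f'|\le Cr^{-1/2}$ on the arc.

If $T(\Delta)$ meets $K$, then $g\le\sqrt r$ on $T(\Delta)$. The set
$K_T=(T^{-1}(K)\cap\Delta)\cup\partial\Delta$ is connected, because $K$ is a
continuum too large to fit in $T(\Delta)$. Thus Lemma~\ref{lem:folding}
applies to $K_T$ and $v=r^{-1/2}g\circ T$. By \eqref{eq:sigma},
\[
  |\hat f'(T(x))|\le Cr^{-1/2}\frac{v(x)}{\dist(x,K_T)},
  \qquad x\in(-1,1)\setminus K_T .
\]
In both cases the part of the arc where $|\hat f'|>t$ has length at most
$Cr(t\sqrt r)^{-3/2}\le Ct^{-3/2}$.

If $E\subset\{|z|\ge1/8\}$, its image $E'$ under $1/z$ lies in $\{|z|\le8\}$
and has length at most $64\Haus(E)$. Hence
\[
  \Haus(f(E))=\int_{E'}|\hat f'|\,|dz|
  \le\int_0^\infty\min\{\Haus(E'),Ct^{-3/2}\}\,dt\le C\Haus(E)^{1/3}.
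\]
If $E\subset\{|z|<1/8\}$, then $\Haus(E)<1$, and $|f'|\le8$ on $E$ by Koebe's
theorem and Schwarz's lemma. This proves \eqref{eq:endpoint}.

\smallskip
\noindent\emph{The range $1\le p<3/2$.}
Let $\mu$ be the measure $W\,d\Haus$ on $f(L\cap\Omega)$. By
Lemma~\ref{lem:green} its mass is at most $\pi^2$, which is \eqref{eq:main}
for $p=1$. For $E_t=\{z\in L\cap\Omega:|f'(z)|>t\}$ we have
$t\Haus(E_t)\le\Haus(f(E_t))<\infty$. Therefore \eqref{eq:endpoint} gives
$\Haus(f(E_t))\le Ct^{-1/2}$. By the distortion theorem, $|\phi'|\ge4/27$ on
$\{|w|\le1/2\}$. So for $t\ge7$ the set $f(E_t)$ lies in $\{|w|>1/2\}$, where
$W\le2$. It follows that, for an absolute constant $A$,
\[
  \mu\{1/|\phi'|>t\}\le\pi^2\min\{1,(A/t)^{1/2}\},\qquad t>0 .
\]
With $a=p-1\in(0,\frac12)$ we conclude that
\[
  \mathcal L_p(\phi,L)
  \le\pi^2\int_0^\infty at^{a-1}\min\{1,(A/t)^{1/2}\}\,dt
  =\frac{\pi^2A^a}{1-2a}.
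\]

\smallskip
\noindent\emph{Proof of \textup{(i)}.}
Let $\Omega_0=\Hh$, $z_0=i$, and $J_n=(4^{-n},2\cdot4^{-n})$ for $n\ge1$. We
have $c_p\to\infty$ as $p\uparrow3/2$, and $t^p\le1+t^{3/2}$ for $t\ge0$.
Hence Lemma~\ref{lem:caps}, with $p$ close enough to $3/2$, gives successively
domains $\Omega_n\supset\Omega_{n-1}$ such that
\[
  \Omega_n\setminus\Omega_{n-1}\subset J_n\times(-1,0],
  \qquad
  \int_{J_n\cap\Omega_n}|f_{\Omega_n}'|^{3/2}\,dx\ge1 .
\]
Their union $\Omega$ is simply connected and lies in $\{y>-1\}$. It coincides
with $\Omega_n$ in the closed vertical strip over $J_n$, and it omits the
endpoints of $J_n$. So each $x\in J_n\cap\Omega$ has the same distance to
$\partial\Omega$ as to $\partial\Omega_n$. Since $g_\Omega\ge g_{\Omega_n}$,
\eqref{eq:basic} gives $|f_\Omega'(x)|\ge|f_{\Omega_n}'(x)|/4$. Summation over
$n$ shows that $\int_{(0,1)\cap\Omega}|f_\Omega'|^{3/2}\,dx=\infty$.

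If \eqref{eq:endpoint} held on subsets of $(0,1)\cap\Omega$ with an exponent
$\nu\in(1/3,1)$, the set where $|f_\Omega'|>t$ would have length
$O(t^{-1/(1-\nu)})$ there. The integral would then converge.

\smallskip
\noindent\emph{Proof of \textup{(ii)}.}
For the maps in Theorem~\ref{thm:disk}, Schwarz's lemma gives
$|\phi'(0)|\ge1$. Hence $\sup\mathcal L_p\ge2\pi c_p$, and $(3-2p)c_p$ is
bounded below by a positive constant on $[1,3/2)$.

\smallskip
\noindent\emph{Proof of \textup{(iii)}.}
Suppose that $\widetilde W(w_0)>W(w_0)$. Choose $z_0\in i\R_+$ and a rotation
so that $f=f_{D_2}$ satisfies $f(0)=w_0$. Let $\tau$ be the function in the
proof of Lemma~\ref{lem:green} for $V=D_2$ and $L=\R$, with $\tau>0$ on $\Hh$.
The Green potential of $\lambda_{D_2}\,dx$ on $(-1,1)$ is
$\pi(\pi/2-|\tau|)$, since this function has the same Laplacian, is bounded,
and vanishes on the boundary of the strip. The upper edges of the two slits
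have harmonic measure $1/2+\tau/\pi$. Thus
\[
  \int_{-1}^1W(f)|f'|\,dx+\frac\pi2\int_{|x|>1}|f'(x+i0)|\,dx
  =\pi\Bigl(\frac\pi2-\tau(z_0)\Bigr)+\frac\pi2\bigl(\pi+2\tau(z_0)\bigr)=\pi^2 .
\]
Replacing $W$ by $\widetilde W$ strictly increases the left side. So there are
a compact interval $I\subset(-1,1)$, a union $J$ of two bounded open intervals
with $\overline J\subset\{|x|>1\}$, and a number $c<c_1=\pi/2$, such that
\[
  \int_I\widetilde W(f)|f'|\,dx+c\int_J|f'|\,dx>\pi^2 .
\]
By the formula for $H_\alpha$, this persists for a suitably rotated
$f_{D_\alpha}$ with $\alpha<2$ close to $2$. Apply Lemma~\ref{lem:caps} to
$D_\alpha$ with $p=1$ and $\psi=1$. As $\eta\to0$, suitably rotated maps
$f_{\Omega'}$ converge to $f_{D_\alpha}$ uniformly near $I$, by the kernel
theorem. Since $\widetilde W\ge1$, for small $\eta$ we get
\[
  \int_{\R\cap\Omega'}\widetilde W(f_{\Omega'})\,|f_{\Omega'}'|\,dx>\pi^2 .
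  \qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{Baernstein}
A. Baernstein II,
\emph{A counterexample concerning integrability of derivatives of conformal
mappings},
J. Analyse Math. \textbf{53} (1989), 253--268.

\bibitem{BrownFlinn}
B. Brown Flinn,
\emph{Hyperbolic convexity and level sets of analytic functions},
Indiana Univ. Math. J. \textbf{32} (1983), no. 6, 831--841.

\bibitem{Crane}
E. Crane,
\emph{A note on the Hayman--Wu theorem},
Comput. Methods Funct. Theory \textbf{8} (2008), no. 2, 615--624.

\bibitem{Duren}
P. L. Duren,
\emph{Univalent Functions},
Grundlehren der mathematischen Wissenschaften, vol. 259, Springer, New York,
1983.

\bibitem{FHM}
J. L. Fern\'andez, J. Heinonen, and O. Martio,
\emph{Quasilines and conformal mappings},
J. Analyse Math. \textbf{52} (1989), 117--132.

\bibitem{HaymanWu}
W. K. Hayman and J. M. G. Wu,
\emph{Level sets of univalent functions},
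Comment. Math. Helv. \textbf{56} (1981), 366--403.

\bibitem{Ivanisvili}
P. Ivanisvili,
\emph{The Hayman--Wu constant is $\pi^2$},
arXiv:2608.12844 (2026).

\bibitem{Jorgensen}
V. J{\o}rgensen,
\emph{On an inequality for the hyperbolic measure and its applications in the
theory of functions},
Math. Scand. \textbf{4} (1956), 113--122.

\bibitem{Nehari}
Z. Nehari,
\emph{The Schwarzian derivative and schlicht functions},
Bull. Amer. Math. Soc. \textbf{55} (1949), 545--551.

\bibitem{OymaHarmonic}
K. {\O}yma,
\emph{Harmonic measure and conformal length},
Proc. Amer. Math. Soc. \textbf{115} (1992), no. 3, 687--689.

\bibitem{OymaConstant}
K. {\O}yma,
\emph{The Hayman--Wu constant},
Proc. Amer. Math. Soc. \textbf{119} (1993), no. 1, 337--338.

\bibitem{Rohde}
S. Rohde,
\emph{On the theorem of Hayman and Wu},
Proc. Amer. Math. Soc. \textbf{130} (2002), no. 2, 387--394.

\bibitem{Solynin}
A. Yu. Solynin,
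\emph{Functional inequalities via polarization},
St. Petersburg Math. J. \textbf{8} (1997), no. 6, 1015--1038.

\bibitem{Villamor}
E. Villamor,
\emph{On a theorem of Baernstein},
Ark. Mat. \textbf{33} (1995), no. 1, 183--197.

\end{thebibliography}
\end{document}
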